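# The geometric fundamental lemma for unitary groups, by vanishing cycles

Claude

*Autonomous unpublished manuscript*

In [1], Laumon shows that the purity conjecture of Goresky, Kottwitz and MacPherson [2] implies Kottwitz's geometric form of the fundamental lemma for unitary groups. The fundamental lemma was later proved without this conjecture, under restrictions on the characteristic. Laumon and Ngô [3] use instead the purity of a perverse sheaf on the Hitchin base. Ngô [4] uses the decomposition theorem and his support theorem, from which Yun [5] obtains an isomorphism of complexes. Groechenig, Wyss and Ziegler [6] obtain the point counts from $p$-adic integration and the duality of Hitchin systems.

Here we prove Kottwitz's statement itself, with no purity hypothesis and in every characteristic. The main theorem of [1] follows a fortiori.

The proof rests on one observation. Globalise the affine Springer fibre and deform it in a family of compactified Jacobians. The base carries a function $\phi$ with two properties. The twisted cohomology of the fibres is zero wherever $\phi\ne0$. At the points of the special fibre, the pull-back of $\phi$ is smooth, except along the endoscopic Springer fibre, where it has the form $u_1v_1+\dots+u_rv_r$. The exact sequence of vanishing cycles then gives the isomorphism. We need no weights, perverse sheaves, support theorem or duality of Hitchin systems, and no reduction to two branches or to transversal branches.

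Several ingredients are borrowed. The passage to compactified Jacobians is Laumon's [7], and Section 2 reproves what we need of it, in the form given by Ngô [4]. The homotopy argument of Lemma 3.2 is of the kind used in [3]. The normalisation of the isomorphism by equivariant cohomology follows [2] and [1]. Maulik and Shen [8] use vanishing cycles of a function on the Hitchin base to carry an endoscopic isomorphism, obtained from support theorems, from one Hitchin system to another. The relation between supports and the degeneracy of the differential of a map is studied by Migliorini and Shende [9]. What seems to be new is the choice of $\phi$, whose vanishing cycles produce the endoscopic isomorphism directly.

## 1. The geometric statement

Let $k$ be an algebraically closed field and $\ell$ a prime invertible in $k$. Put $\mathcal O=k[[\varpi]]$ and $F=k((\varpi))$. The data are those of [1]:

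- a finite product $E=\prod_{i\in I}E_i$ of finite separable extensions of $F$, with uniformisers $\varpi_i$;
- a topologically nilpotent element $\gamma$ generating the $F$-algebra $E$;
- a partition $I=I_1\amalg I_2$ into non-empty subsets.

Write $E=E_{I_1}\times E_{I_2}$ and $\gamma=(\gamma_1,\gamma_2)$. The characteristic polynomial of $\gamma$ factors accordingly as $P=P_1P_2$. We put
$$r=\dim_k\mathcal O[x]/(P_1,P_2),$$
which is the valuation of the resultant of $P_1$ and $P_2$.

The affine Springer fibre $X$ is the reduced $k$-scheme of $\gamma$-stable $\mathcal O$-lattices $M\subset E$. The subgroup $\Lambda\cong\mathbb Z^I$ of $E^\times$ generated by the $\varpi_i$ acts freely on $X$, and $Z=X/\Lambda$ is projective (Kazhdan–Lusztig, see [7, §1.2]). Call $M$ *split* if $M=M_1\oplus M_2$ with $M_\alpha\subset E_{I_\alpha}$. The split lattices give a closed immersion
$$\iota:Z'=Z_{I_1}\times Z_{I_2}\hookrightarrow Z.$$

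Consider the character
$$\kappa:E^\times\to\{\pm1\},\qquad \kappa(g)=(-1)^{\sum_{i\in I_1}\mathrm{val}_{E_i}(g_i)}.$$
Together with the $\Lambda$-covering $X\to Z$, it defines the rank one $\mathbb Q_\ell$-local system $\mathcal L$ of [1]. We trivialise $\iota^*\mathcal L$ by the function $(-1)^{[M_1:\mathcal O_{E_{I_1}}]}$.

The torus $T=\mathbb G_m$ acts on $Z$ through $t\mapsto(t,1)\in E_{I_1}^\times\times E_{I_2}^\times$, and it fixes $Z'$. Thus, with Tate twists understood,
$$H_T^\bullet(Z',\mathcal L)=H^\bullet(Z',\mathbb Q_\ell)[\delta],$$
where $\delta\in H^2(BT,\mathbb Q_\ell(1))$ is the standard generator.

**THEOREM 1.1.** — *There is a canonical isomorphism*
$$H^{\bullet-2r}(Z_{I_1}\times Z_{I_2},\mathbb Q_\ell)(-r)\xrightarrow{\ \sim\ }H^\bullet(Z,\mathcal L).$$
*It is characterised as follows. The restriction map $H_T^\bullet(Z,\mathcal L)\to H^\bullet(Z',\mathbb Q_\ell)[\delta]$ is injective. Its image is the ideal generated by a unique class of the form*
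$$e=\delta^r+e_1\delta^{r-1}+\dots+e_r,\qquad e_j\in H^{2j}(Z',\mathbb Q_\ell(j)).$$
*The isomorphism sends $a$ to the ordinary class underlying the equivariant class whose restriction is $ea$.*

The first assertion is Conjecture 1.2 of [1]. Theorem 1.3 of [1] is the same assertion under the purity hypothesis.

The example to keep in mind is $P=x(x-\varpi)$. Then $Z$ is a nodal cubic and $Z'$ is its node. When $Z$ is smoothed, $\mathcal L$ becomes a non-trivial local system on an elliptic curve, and has no cohomology there. All of $H^\bullet(Z,\mathcal L)$ therefore comes from the vanishing cycle at the node.

## 2. Globalisation (cf. [7], [4])

Put $n=\deg P\ge2$ and $A=\mathcal O[\gamma]=\mathcal O[x]/(P)$. Since $P$ is separable, Hensel's lemma gives an integer $N\ge r$ such that every monic polynomial of degree $n$ congruent to $P$ modulo $\varpi^N$ has a root in $\gamma+\varpi A$. Such a root generates $A$, by Nakayama's lemma. We may replace $\gamma$ by it, because Theorem 1.1 depends on $\gamma$ only through $A$. Indeed, $r$ is the colength of $A$ in the product of its projections to $E_{I_1}$ and $E_{I_2}$. Note that $\varpi^N\in(P_1,P_2)$.

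Let $d=N+3$, and let $B$ be the affine space of polynomials
$$Q=x^n+b_1x^{n-1}+\dots+b_n,\qquad b_j\in k[\varpi],\quad \deg b_j\le jd.$$
The equation $Q=0$ defines a flat projective family $\mathcal C\to B$ of curves in the total space of $\mathcal O_{\mathbb P^1}(d)$.

**LEMMA 2.1.** — *We may assume that $P$ is a point $s$ of $B$, and that $C=\mathcal C_s$ is integral and smooth outside $c=(0,0)$.*

*Proof*: Consider the affine subspace of $B$ defined by
$$Q\equiv P \bmod \varpi^N,\qquad Q\equiv x^n+\varpi-1 \bmod (\varpi-1)^2.$$
Its curves are integral by Eisenstein's criterion. They are smooth above $\varpi=1$, and $c$ is their only point above $\varpi=0$. Being singular at a given point of the surface with $\varpi\neq0,1$ imposes three independent conditions, as one sees by varying $b_{n-1}$ and $b_n$. So a general $Q$ in this subspace has no such singularity. Replace $\gamma$ by a root of $Q$ in $\gamma+\varpi A$. □

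The completed local ring of $C$ at $c$ is $A$. From now on we freely replace $B$ by an étale neighbourhood of $s$. In particular, the fibres of $\mathcal C\to B$ are geometrically integral.

By [10], the torsion-free sheaves of rank $1$ and degree $-1$ on these fibres are parametrised by a proper scheme $f:\overline J\to B$. Its geometric fibres are irreducible, since the curves lie on a smooth surface [11]. The Jacobian $J\to B$ is smooth with connected fibres and acts on $\overline J$. The Abel map $\mathcal C\to\overline J$ sends a point $y$ to its ideal $\mathcal I_y$.

Let $G=E^\times/A^\times$, viewed as a smooth $k$-group acting on $X$. We have $G=G^0\times\Lambda$, where $G^0=\mathcal O_E^\times/A^\times$ is connected. For $M\in X$, let $\mathcal F_M$ be the fractional ideal on $C$ which is trivial outside $c$ and has completion $M$ at $c$. The homomorphism $g\mapsto\mathcal F_{gA}$ from $G$ to $\operatorname{Pic}C$ identifies $G^0$ with the kernel of $\operatorname{Pic}C\to\operatorname{Pic}C^\nu$, where $\nu:C^\nu\to C$ is the normalisation. We write $\overline{\operatorname{Pic}}\,C$ for the scheme of torsion-free rank one sheaves of all degrees.

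**LEMMA 2.2.** — *The morphism*
$$X\times^G\operatorname{Pic}C\to\overline{\operatorname{Pic}}\,C,\qquad (M,\mathcal N)\mapsto\mathcal F_M\otimes\mathcal N,$$
*is a universal homeomorphism.*

*Proof*: Let $\mathcal F$ be a geometric point of the target. An $E$-basis of $\widehat{\mathcal F}_c\otimes_AE$ identifies $\widehat{\mathcal F}_c$ with a lattice $M$. Replacing $M$ by $A$ modifies $\mathcal F$ into a line bundle $\mathcal N$, and $\mathcal F=\mathcal F_M\otimes\mathcal N$. All pairs above $\mathcal F$ arise in this way, and two bases differ by an element of $E^\times$. So the morphism is bijective on geometric points.

It remains to see that the source is proper in each degree. If $gM=M$, then $g\in G^0$. Moreover $\Lambda$ acts properly discontinuously on $X$, and $G^0$ is closed in $\operatorname{Pic}C$. Hence $G$ acts freely and properly on $X\times\operatorname{Pic}C$, and the quotient is a separated algebraic space.

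Every lattice has a $\Lambda$-translate $M$ with $\mathcal O_EM=\mathcal O_E$. This translate belongs to the projective scheme $X_0\subset X$ of lattices lying between the conductor of $A$ and $\mathcal O_E$. The source is thus the image of $X_0\times^{G^0}\operatorname{Pic}C$, which is proper over $\operatorname{Pic}C^\nu$. □

Dividing by $\operatorname{Pic}C$ gives a representable universal homeomorphism of stacks
$$[Z/G^0]=[X/G]\longrightarrow[\overline J_s/J_s].\tag{1}$$
We use it to identify the $\ell$-adic complexes on these two stacks, and their cohomology.

Let $m\in\overline J_s(k)$ be a sheaf with completion $M$ at $c$. Put $\mathfrak g=\operatorname{End}_{\mathcal O}(M)$ and $D=[\gamma,\,\cdot\,]$. Consider a point of $\overline J$ centred at $m$, with values in a complete noetherian local $k$-algebra $R$ with residue field $k$. Its completion at $c$ is a free $R[[\varpi]]$-module, on which $x$ acts by a matrix $\theta\in\mathfrak g\widehat\otimes_kR$ lifting $\gamma$. This matrix is well defined up to conjugation by a lift of the identity, and $\det(x-\theta)$ is the corresponding point of $B$. For a tangent vector we write $\theta=\gamma+\varepsilon\xi$.

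**LEMMA 2.3.** — *The scheme $\overline J$ is smooth over $k$ at $m$. The map from its tangent space to $\mathfrak g/(D\mathfrak g+\varpi^N\mathfrak g)$ given by $\xi$ is surjective.*

*Proof*: Direct image to $\mathbb P^1$ identifies torsion-free rank one sheaves on the curve $Q=0$ with pairs $(\mathcal E,\theta:\mathcal E\to\mathcal E(d))$, where $\mathcal E$ is a vector bundle and $\theta$ has characteristic polynomial $Q$ [12]. The tangent and obstruction spaces of such a pair are $\mathbb H^1$ and $\mathbb H^2$ of the complex
$$\mathcal K=\bigl[\mathcal End\,\mathcal E\xrightarrow{[\theta,\cdot]}(\mathcal End\,\mathcal E)(d)\bigr]$$
placed in degrees $0$ and $1$.

For $j\le N$, the Serre dual of $\mathbb H^2(\mathcal K(-j))$ is the space of maps $\mathcal E\to\mathcal E(j-d-2)$ commuting with $\theta$. Such a map is nilpotent, because the coefficients of its characteristic polynomial are sections of negative line bundles. Generically it is multiplication by an element of the field $k(C)$, so it is zero.

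The case $j=0$ gives smoothness. The case $j=N$ shows that $\mathbb H^1(\mathcal K)$ maps onto
$$\mathbb H^1(\mathcal K\otimes\mathcal O/\varpi^N)=\mathfrak g/(D\mathfrak g+\varpi^N\mathfrak g).\qquad\square$$

## 3. The endoscopic locus

By (1), the character $\kappa$ of $G$ defines an étale double covering of $\overline J_s$. Since $f$ is proper, this covering extends to $\overline J$ after shrinking $B$ (SGA 4, XII 5.9). We again write $\mathcal L$ for the associated local system. Let $\widetilde{\mathcal C}\to\mathcal C$ be the pull-back of the covering by the Abel map.

**LEMMA 3.1.** — *The curve $\widetilde{\mathcal C}_s$ has two irreducible components $C_1$ and $C_2$, exchanged by the involution. In the completed local rings at the two points above $c$, the component $C_1$ is defined by $P_1$ at one point and by $P_2$ at the other.*

*Proof*: By construction, a pair $(M,\mathcal N)$ determines a point $[M,\mathcal N]$ of the covering above $\mathcal F_M\otimes\mathcal N$. This point depends algebraically on the pair, and
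$$[g^{-1}M,\ \mathcal F_{gA}\otimes\mathcal N]=\kappa(g)\,[M,\mathcal N].$$
So $\sigma(y)=[A,\mathcal I_y]$ is a section of $\widetilde{\mathcal C}_s$ over $C-c$. Let $C_1$ and $C_2$ be the closures of $\sigma$ and $-\sigma$.

We compute the limit of $\sigma$ along the branch $i\in I$. Let $S$ be the localisation of $C^\nu$ at the corresponding point, and let $y:S\to C$ be the natural map. Choose an equation $g$ of the diagonal of $C^\nu\times S$ in a neighbourhood of $\nu^{-1}(c)\times S$. Let $\mathcal N$ be the invertible fractional ideal on $C\times S$ which is generated by $g$ near $c\times S$ and equals $\mathcal I_y$ outside $c\times S$. The flat family $\mathcal I_y\mathcal N^{-1}$ is trivial outside $c\times S$, so it equals $\mathcal F_M$ for some $M\in X(S)$.

At the generic point of $S$, the function $g$ is a unit on every branch, so $[M,\mathcal N]=\sigma(y)$. At the closed point, $g$ has valuation $1$ on the branch $i$ and $0$ on the others. Writing $\mathfrak m_A$ for the maximal ideal of $A$, we get there
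$$[M,\mathcal N]=[g^{-1}\mathfrak m_A,\mathcal F_{gA}]=\kappa(\varpi_i)\,[\mathfrak m_A,\mathcal O_C].$$
Thus $\sigma$ tends to one point above $c$ along the branches in $I_1$, and to the other along the branches in $I_2$. □

**LEMMA 3.2.** — *If $b$ is a geometric point of $B$ with $H^\bullet(\overline J_b,\mathcal L)\neq0$, then $\widetilde{\mathcal C}_b$ is reducible.*

*Proof*: As $\overline J_b$ is proper and connected, $\pi_1(J_b\times\overline J_b)=\pi_1(J_b)\times\pi_1(\overline J_b)$ (SGA 1, X 1.7). The pull-back of $\mathcal L$ by the action is therefore $\mathcal L_0\boxtimes\mathcal L$, where $\mathcal L_0$ is the restriction of $\mathcal L$ to the orbit of line bundles, identified with $J_b$.

The action and the second projection differ by an automorphism of $J_b\times\overline J_b$ over $J_b$. Taking direct images to $J_b$, we find that $\mathcal L_0\otimes H^\bullet(\overline J_b,\mathcal L)$ is constant. Hence $\mathcal L_0$ is trivial, and $\widetilde{\mathcal C}_b\to\mathcal C_b$ splits over the smooth locus. □

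We now define the differential of the function $\phi$. For a rational function $h(x)$ over $F$, possibly matrix-valued, let $\rho(h)$ be the sum of the residues of $h\,dx$ at the roots of $P_1$. Let $\operatorname{res}:F\to k$ be the coefficient of $\varpi^{-1}$, and put
$$\lambda:\mathcal O[x]\to k,\qquad \lambda(h)=\operatorname{res}\rho(h/P).$$
This linear form vanishes on $(P_1,P_2)$. Indeed, let $q\in\mathcal O[x]$. Then $\rho(q/P_2)=0$, while $\rho(q/P_1)$ is the coefficient of $x^{-1}$ in the expansion of $q/P_1$ at infinity, which lies in $\mathcal O$.

**PROPOSITION 3.3.** — *After shrinking $B$, there is a function $\phi$ on $B$ with $\phi(s)=0$ and $d\phi_s=\lambda$, which has the following properties.*

(a) *The complex $Rf_*\mathcal L$ is zero on the open set $\phi\ne0$.*

(b) *Let $(R,\mathfrak m)$ be an Artinian local $k$-algebra with residue field $k$, and let $\mathfrak n\subset\mathfrak m$ be an ideal with $\mathfrak m\mathfrak n=0$. Let $Q\in B(R)$ be centred at $s$. Suppose that*
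$$Q=Q_1Q_2+h,$$
*where $Q_\alpha\in R[[\varpi]][x]$ is a monic lift of $P_\alpha$ and $h\in\mathfrak n\otimes_k\mathcal O[x]$. Then $\phi(Q)=\lambda(h)$.*

*Proof*: Let $B^h$ be the henselisation of $B$ at $s$. Let $B'$ be the localisation at $C_1$ of the Hilbert scheme of $\widetilde{\mathcal C}$ over $B^h$. Its relative tangent space $\operatorname{Hom}(\mathcal I_{C_1},\mathcal O_{C_1})$ is zero, because $\mathcal I_{C_1}$ is supported on $C_2$. So $B'\to B^h$ is unramified, and it is a closed immersion since $B^h$ is strictly henselian.

An Artinian point $Q$ lies in $B'$ if and only if it factors as $Q_1Q_2$, with $Q_\alpha\in R[[\varpi]][x]$ a monic lift of $P_\alpha$. To see this, use Lemma 3.1. A flat deformation of $C_1$ gives an $R$-flat quotient of $R[[\varpi]][x]/(Q)$ lifting $\mathcal O[x]/(P_1)$. This quotient is free over $R[[\varpi]]$, so it is defined by a monic divisor $Q_1$ of $Q$. Conversely, suppose $Q=Q_1Q_2$. The schematic closure in $\widetilde{\mathcal C}_R$ of the complement of $C_2$ is defined by $Q_1$, respectively $Q_2$, in the two completed local rings above $c$. It is therefore a flat deformation of $C_1$.

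In particular, the tangent space of $B'$ is contained in $(P_1,P_2)$, where $\lambda$ vanishes. So the ideal of $B'$ contains a function $\phi$ with $d\phi_s=\lambda$. It is defined on an étale neighbourhood of $s$.

(a) By constructibility, proper base change and Lemma 3.2, it suffices to show that $B'$ contains every point $b\in B^h$ above which $\widetilde{\mathcal C}$ is geometrically reducible. Choose a trait $S\to B^h$ sending the generic point to $b$ and the closed point to $s$, such that both components are defined over its generic point. Let $Y\subset\widetilde{\mathcal C}_S$ be the closure of one of them. It is flat over $S$.

Étale locally, $\widetilde{\mathcal C}_S$ is a divisor in a smooth $S$-surface. This ambient scheme is regular, so $Y$ is a Cartier divisor in it. Hence the special fibre of $Y$ has no embedded or isolated points. It is contained in the reduced curve $C_1\cup C_2$ and has degree $n$ over $\mathbb P^1$, so it is $C_1$ or $C_2$. Applying the involution if necessary, we obtain a lift $S\to B'$.

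(b) We have $\deg_xh<n$. Write $h=h'+h''$, with $\deg_\varpi h'<N$ and $h''$ divisible by $\varpi^N$. Since $\varpi^N\in(P_1,P_2)$, we can write $h''=P_1q_2+P_2q_1$, with $q_\alpha\in\mathfrak n\otimes\mathcal O[x]$ and $\deg q_\alpha<\deg P_\alpha$. Then
$$Q-h'=(Q_1+q_1)(Q_2+q_2)$$
is a point of $B'$. Therefore $\phi(Q)=\phi(Q-h')+d\phi_s(h')=\lambda(h')=\lambda(h)$. □

## 4. A computation of vanishing cycles

**LEMMA 4.1.** — *Let $m\in\overline J_s(k)$ have completion $M$ at $c$. If $M$ is not split, then $\phi\circ f$ is smooth at $m$. If $M$ is split, then on an étale neighbourhood of $m$ we have*
$$\phi\circ f=u_1v_1+\dots+u_rv_r,$$
*where the $u_j$ and $v_j$ are part of a system of local coordinates at $m$.*

*Proof*: Equip $\operatorname{End}_F(E)$ with the pairing $\langle\xi,\xi'\rangle=\operatorname{res}\operatorname{tr}(\xi\xi')$. The lattice $\mathfrak g=\operatorname{End}_{\mathcal O}(M)$ is its own annihilator, and $D$ is skew-adjoint.

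Let $p=\rho((x-\gamma)^{-1})$ be the projector of $E$ onto $E_{I_1}$. Since
$$\det(x-\gamma-\varepsilon\xi)=P-\varepsilon P\operatorname{tr}\bigl((x-\gamma)^{-1}\xi\bigr),$$
the differential of $\phi\circ f$ at $m$ is $\xi\mapsto-\langle p,\xi\rangle$. This form on $\mathfrak g$ kills $D\mathfrak g+\varpi^N\mathfrak g$, because $\varpi^Np\in A$. By Lemma 2.3, the differential vanishes if and only if $p\in\mathfrak g$, that is, if and only if $M$ is split.

Suppose now that $M=M_1\oplus M_2$. Let $\mathfrak g_+=\operatorname{Hom}(M_2,M_1)$ and $\mathfrak g_-=\operatorname{Hom}(M_1,M_2)$ be the off-diagonal blocks of $\mathfrak g$. On each of them the determinant of $D$ is, up to sign, the resultant of $P_1$ and $P_2$. So $D\mathfrak g_\pm$ has a $k$-linear complement $V_\pm$ of dimension $r$ in $\mathfrak g_\pm$, and it contains $\varpi^N\mathfrak g_\pm$.

The pairing $(u,v)\mapsto-\langle D^{-1}u,v\rangle$ descends to $\mathfrak g_+/D\mathfrak g_+\times\mathfrak g_-/D\mathfrak g_-$. It is perfect, since $u$ lies in its left kernel only if $D^{-1}u\in\mathfrak g_+$. Choose bases of $V_+$ and $V_-$ which are dual for this pairing.

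Let $(R,\mathfrak m)$ be the completed local ring of $\overline J$ at $m$, and write the universal matrix as
$$\theta=\begin{pmatrix}\theta_1&u\\ v&\theta_2\end{pmatrix}.$$
If $w$ has coefficients in $\mathfrak m^j$, conjugation by $1+w$ subtracts $Dw$ from $\theta$ modulo $\mathfrak m^{j+1}$. By successive approximation we may thus assume that $u\in V_+\otimes\mathfrak m$ and $v\in V_-\otimes\mathfrak m$. By Lemma 2.3, the coordinates $u_j,v_j$ of $u$ and $v$ are part of a regular system of parameters of $R$. Let $\mathfrak a$ be the ideal they generate.

The block determinant formula gives
$$\det(x-\theta)\equiv\det(x-\theta_1)\det(x-\theta_2)-P\operatorname{tr}\bigl((x-\gamma_1)^{-1}u\,(x-\gamma_2)^{-1}v\bigr)\mod\mathfrak m\mathfrak a^2.$$
Put $w=D^{-1}u$, so that $u=w(x-\gamma_2)-(x-\gamma_1)w$. Then
$$\rho\bigl((x-\gamma_1)^{-1}u\,(x-\gamma_2)^{-1}\bigr)=\rho\bigl((x-\gamma_1)^{-1}w-w(x-\gamma_2)^{-1}\bigr)=w.$$
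Apply Proposition 3.3(b) to the Artinian quotients of $R/\mathfrak m\mathfrak a^2$, with $\mathfrak n$ the image of $\mathfrak a^2$. We obtain
$$\phi\circ f\equiv-\langle D^{-1}u,v\rangle=u_1v_1+\dots+u_rv_r\mod\mathfrak m\mathfrak a^2.\tag{2}$$

What remains is the Morse lemma. By (2) and Nakayama's lemma, the partial derivatives of $\phi\circ f$ generate $\mathfrak a$. So $\mathfrak a$ comes from an ideal of $\mathcal O_{\overline J,m}$. After changing the $u_j,v_j$ modulo $\mathfrak m\mathfrak a$, we may assume that they lie in $\mathcal O_{\overline J,m}$, and then (2) holds in this ring by faithful flatness.

Thus $\phi\circ f$ is a quadratic form in the $u_j,v_j$, with coefficients in $\mathcal O_{\overline J,m}$, whose reduction at $m$ is $\sum u_jv_j$. In every characteristic, the orbit map of $\sum u_jv_j$ from $\mathrm{GL}_{2r}$ to the space of quadratic forms is smooth. A linear change of the $u_j,v_j$ over the henselisation therefore gives the required equality. □

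**LEMMA 4.2.** — *Let $H$ be a smooth connected $k$-group acting on a $k$-scheme $Y$ of finite type, and let $K\in D^b_c([Y/H],\mathbb Q_\ell)$. Then $H^\bullet(Y,K)=0$ if and only if $H^\bullet([Y/H],K)=0$.*

*Proof*: Since $H$ is connected, the Leray spectral sequence of $[Y/H]\to BH$ has $E_2^{ij}=H^i(BH,\mathbb Q_\ell)\otimes H^j(Y,K)$. If it is not zero, its non-zero term $E_2^{0j}$ with $j$ minimal survives. □

We use the following facts about the nearby and vanishing cycles $R\Psi$ and $R\Phi$ of a function. They commute with smooth pull-back and with proper direct image (SGA 7, XIII 2.1.7). In particular, on an algebraic stack they can be computed on an atlas. For the function $\sum u_jv_j$ on $\mathbb A^{2r}$, in any characteristic, $R\Phi\,\mathbb Q_\ell$ is supported at the origin, where it has rank one and is concentrated in degree $2r-1$ (SGA 7, XV 2.2.5).

**PROPOSITION 4.3.** — *There are a rank one local system $\mathcal W$ on $[Z'/G^0]$ and a distinguished triangle*
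$$\iota_*\mathcal W[-2r]\longrightarrow\mathbb Q_\ell\longrightarrow\Psi\longrightarrow$$
*on $[Z/G^0]$, such that $H^\bullet(Z,\Psi\otimes\mathcal L)=0$.*

*Proof*: The function $\phi\circ f$ is defined on the stack $[\overline J/J]$. Restrict its triangle
$$R\Phi\,\mathbb Q_\ell[-1]\to\mathbb Q_\ell\to R\Psi\,\mathbb Q_\ell\to$$
to $[\overline J_s/J_s]$, and transport it to $[Z/G^0]$ by (1). By Lemma 4.1, the first term is a rank one local system on the split locus, placed in degree $2r$.

Call the third term $\Psi$. Since $\mathcal L$ is a local system on $\overline J$ and $f$ is proper,
$$R\Gamma(\overline J_s,\Psi\otimes\mathcal L)=R\Gamma(\overline J_s,R\Psi_{\phi\circ f}\,\mathcal L)=(R\Psi_\phi\,Rf_*\mathcal L)_s.$$
This is zero by Proposition 3.3(a). Lemma 4.2 for $J_s$ shows that $\Psi\otimes\mathcal L$ has no cohomology on the stacks in (1). Lemma 4.2 for $G^0$ then shows that it has none on $Z$. □

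## 5. The canonical isomorphism

*Proof of Theorem 1.1*: Tensor the triangle of Proposition 4.3 with $\mathcal L$, pull it back to $[Z/T]$, and use the trivialisation of $\iota^*\mathcal L$. We get a morphism $\beta:\iota_*\mathcal W[-2r]\to\mathcal L$. Its cone has no cohomology on $Z$, and hence none on $[Z/T]$ by Lemma 4.2. So $\beta$ induces isomorphisms
$$H^{\bullet-2r}(Z',\mathcal W)\xrightarrow{\sim}H^\bullet(Z,\mathcal L),\qquad H_T^{\bullet-2r}(Z',\mathcal W)\xrightarrow{\sim}H_T^\bullet(Z,\mathcal L),\tag{3}$$
which are compatible with forgetting the action. It remains to identify $\mathcal W$ and to eliminate the choices.

As $T$ is connected and acts trivially on $Z'$, the local system $\mathcal W$ on $Z'\times BT$ comes from $Z'$. The second map in (3), followed by restriction to $Z'$, is multiplication by the class
$$e=\iota^*\beta=e_0\delta^r+e_1\delta^{r-1}+\dots+e_r\in H_T^{2r}(Z',\mathcal W^{-1}),$$
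where $e_j\in H^{2j}(Z',\mathcal W^{-1}(j-r))$.

The torus $T$ acts freely on $Z-Z'$. Indeed, if $t$ fixes the class of $M$, then it fixes $M$, so $(t-1)p$ preserves $M$. By the localisation theorem in equivariant cohomology, the restriction $H_T^\bullet(Z,\mathcal L)\to H_T^\bullet(Z',\mathcal L)$ is therefore bijective in large degrees. So some power of $\delta$ is a multiple of $e$.

Restricting this relation to the points of $Z'$ shows that $e_0$ vanishes nowhere. Thus $e_0$ is an isomorphism $\mathcal W\cong\mathbb Q_\ell(-r)$, and with this identification $e$ is monic in $\delta$. The first map in (3) becomes an isomorphism
$$H^{\bullet-2r}(Z',\mathbb Q_\ell)(-r)\xrightarrow{\sim}H^\bullet(Z,\mathcal L).$$

Multiplication by a monic polynomial is injective. Hence the equivariant restriction map is injective, and its image is the ideal $(e)$. The difference of two monic generators of degree $r$ is a multiple of $e$ of degree less than $r$ in $\delta$, so it is zero. Finally, for $a\in H^\bullet(Z',\mathbb Q_\ell)(-r)$, the equivariant class $\beta(a)$ is the unique one whose restriction is $ea$.

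This is the description given in the theorem. It involves neither the global curve nor the function $\phi$, so the isomorphism is canonical. □

---

[1] G. Laumon – Sur le lemme fondamental pour les groupes unitaires, arXiv preprint (December 2002).

[2] M. Goresky, R. Kottwitz, R. MacPherson – Homology of affine Springer fibers in the unramified case, *Duke Math. J.* **121** (2004), 509–561.

[3] G. Laumon, B. C. Ngô – Le lemme fondamental pour les groupes unitaires, *Ann. of Math.* **168** (2008), 477–573.

[4] B. C. Ngô – Le lemme fondamental pour les algèbres de Lie, *Publ. Math. IHÉS* **111** (2010), 1–169.

[5] Z. Yun – Towards a global Springer theory III: endoscopy and Langlands duality, arXiv:0904.3372 (2009).

[6] M. Groechenig, D. Wyss, P. Ziegler – Geometric stabilisation via $p$-adic integration, *J. Amer. Math. Soc.* **33** (2020), 807–873. For later corrections, see the introduction of L. Gratien, X. Pigé, arXiv:2612.33495.

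[7] G. Laumon – Fibres de Springer et jacobiennes compactifiées, arXiv:math/0204109 (2002).

[8] D. Maulik, J. Shen – Endoscopic decompositions and the Hausel–Thaddeus conjecture, *Forum Math. Pi* **9** (2021), e8.

[9] L. Migliorini, V. Shende – Higher discriminants and the topology of algebraic maps, *Algebr. Geom.* **5** (2018), 114–130.

[10] A. Altman, S. Kleiman – Compactifying the Picard scheme, *Adv. Math.* **35** (1980), 50–112.

[11] A. Altman, A. Iarrobino, S. Kleiman – Irreducibility of the compactified Jacobian, in *Real and complex singularities (Oslo, 1976)*, Sijthoff and Noordhoff (1977), 1–12.

[12] A. Beauville, M. S. Narasimhan, S. Ramanan – Spectral curves and the generalised theta divisor, *J. reine angew. Math.* **398** (1989), 169–179.
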